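\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}

\newcommand{\cal}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\| #1\|}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Contractive Representations of Nest Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every contractive representation of a nest algebra is completely contractive, with no assumption of weak* continuity. For the upper triangular operators on $\ell^2(\bb N)$ this answers a question of Paulsen and Raghupathi. The proof combines the solution of the Kadison--Singer problem with a stopping time argument and a chain of Schur complements. We also obtain a factorization of matrices over block triangular algebras whose length and scalar factors do not depend on the algebra.
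\end{abstract}

\maketitle

\section{Introduction}

Let $\cal A$ be a unital algebra of operators. Throughout, a \emph{representation} of $\cal A$ is a contractive unital homomorphism $\rho:\cal A\to B(\cal H)$. It is \emph{completely contractive} if each of the induced maps $\rho_d$ on $M_d(\cal A)$ is contractive. Arveson~\cite{Ar1} showed that these are exactly the representations that dilate to $*$-representations of a $C^*$-algebra containing $\cal A$.

A \emph{nest} $\cal N$ is a complete chain of projections containing $0$ and $1$, and the \emph{nest algebra} $\Alg\cal N$ consists of the operators leaving their ranges invariant. In finite dimensions these are the block upper triangular algebras, and their representations are completely contractive by work of McAsey and Muhly~\cite{MM} and Paulsen and Power~\cite{PP}. Paulsen, Power and Ward~\cite{PPW} extended this to the weak*-continuous representations of any nest algebra; see also~\cite{DPP}. Their method is weak* approximation by finite-dimensional algebras, so it gives no information about, say, a representation that annihilates the compact operators.

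Paulsen and Raghupathi~\cite{PR} studied the problem for logmodular algebras. They singled out the algebra $\cal T$ of upper triangular operators on $\ell^2=\ell^2(\bb N)$ and asked whether all its representations are completely contractive. They pointed out that this was open even for representations that are contractive on rows and columns of length two, a hypothesis that suffices for logmodular uniform algebras by a theorem of Foia\c s and Suciu~\cite{FS}. The structural conjectures of~\cite{PR} were later proved by Juschenko~\cite{Ju} and by Bhat and Kumar~\cite{BK}. The latter showed that every reflexive logmodular subalgebra of $B(\cal H)$, with $\cal H$ separable, is a nest algebra.

We prove that every representation of $\cal T$ is completely contractive (Theorem~\ref{main}), and we deduce the same for every nest algebra (Theorem~\ref{nest}). This settles both questions about $\cal T$, and by~\cite{BK} it settles the problem of~\cite{PR} for all reflexive logmodular subalgebras of $B(\cal H)$, $\cal H$ separable. We do not settle it for logmodular subalgebras of arbitrary $C^*$-algebras.

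We have to show that $\Re W\ge0$ implies $\Re\rho_d(W)\ge0$. In finite dimensions this can be done by eliminating one coordinate at a time. For a general representation of $\cal T$ only finitely many steps are allowed, so each step has to cover many length scales at once. In Section~4 we use the theorem of Marcus, Spielman and Srivastava~\cite{MSS} to make such a step when $W$ has small normalized Hilbert--Schmidt norm on the scales involved. In Section~5 a stopping time argument, modelled on Carleson's corona construction~\cite{Ga}, divides the scales into steps of this kind. It may produce infinitely many generations, and these must be decoupled. This is possible for the representations that we call \emph{tight}, and Section~3 reduces the problem to that case. Section~6 treats factorization and general nests.

\section{Definitions and Preliminary Results}

Let $\cal B=B(\ell^2)$, let $(\delta_t)$ be the standard basis, and let $E(x)$ be the diagonal part of $x\in\cal B$. The map $E$ is multiplicative on $\cal T$. We write $P_S$ for the projection onto $\ell^2(S)$ and $\norm{\cdot}_2$ for the Hilbert--Schmidt norm. An operator is \emph{accretive} if its real part is positive. Each positive invertible element of $\cal B$ has a Cholesky factorization $c^*c$, with $c,c^{-1}\in\cal T$ and $E(c)\ge0$~\cite{Ar2}. A representation restricts to a $*$-homomorphism on any $C^*$-subalgebra.

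We need two known results.

\begin{thm}[Marcus--Spielman--Srivastava]\label{mss}
Let $x\in\cal B$.
\begin{enumerate}
\item If $0\le x\le1$, $\norm{E(x)}\le\delta$ and $n\ge1$, there are diagonal projections $e_1,\dots,e_n$ with sum $1$ such that $\norm{e_ixe_i}\le(n^{-1/2}+\delta^{1/2})^2$.
\item If $E(x)=0$ and $\eta>0$, there are finitely many diagonal projections $e_i$ with sum $1$ such that $\norm{e_ixe_i}\le\eta$.
\end{enumerate}
\end{thm}

For matrices, (1) is \cite[Corollary 1.5]{MSS}, applied to the vectors $x^{1/2}\delta_t$ completed to a resolution of the identity, and (2) is the paving theorem of~\cite{MSS}. Both pass to $\ell^2$ by compactness.

\begin{lemma}[Haagerup]\label{haag}
Let $\pi$ be a $*$-representation of a $C^*$-algebra $\cal C$, and suppose that $\norm{[T,\pi(x)]}\le\gamma\norm x$ for $x\in\cal C$. Then $\norm{[1\otimes T,\pi_N(x)]}\le4\gamma\sqrt N\norm x$ for $x\in M_N(\cal C)$.
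\end{lemma}

Indeed, a bounded homomorphism $u$ on $\cal C$ satisfies $\norm{\sum u(x_i)^*u(x_i)}\le\norm u^4\norm{\sum x_i^*x_i}$ (\cite{Ha}, \cite[Theorem 7.1]{Pi}). Apply this to the columns of $x$, with $u=\left[\begin{smallmatrix}\pi&\gamma^{-1}[T,\pi]\\0&\pi\end{smallmatrix}\right]$.

The conclusion of the next lemma was obtained in~\cite{PR} under the row and column hypothesis. The use of an invariant mean to linearize a Lipschitz map goes back to Lindenstrauss and Pe\l czy\'nski; see \cite[Chapter 7]{BL}.

\begin{lemma}\label{ext}
A representation $\rho$ of $\cal T$ has a positive linear extension $\Phi$ to $\cal B$, and $\rho(f)^*\rho(f)\le\Phi(f^*f)$ for $f\in\cal T$.
\end{lemma}

\begin{proof}
Put $F(c^*c)=\rho(c)^*\rho(c)$ for $c$ invertible in $\cal T$. If $c^*c\le b^*b$ then $\norm{\rho(cb^{-1})}\le1$, so $F$ is well defined and order preserving. It is positively homogeneous, and hence Lipschitz near $1$. Also $F(c^*pc)=\rho(c)^*F(p)\rho(c)$. For $x=x^*$, let $D(x)$ be the weak* limit of $n(F(1+x/n)-1)$ along a fixed free ultrafilter. Then $D$ is order preserving, and the choice $c=1+f/n$ gives
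\[D(x+f+f^*)=D(x)+\rho(f)+\rho(f)^*\qquad(f\in\cal T).\]
In particular $\norm{D(x+y)-D(y)}\le\norm x$. Let $\Phi(x)$ be the average of $D(x+y)-D(y)$ over $y$ with respect to an invariant mean on the additive group $\cal B_{sa}$. Then $\Phi$ is additive and positive, hence real linear, and its complexification extends $\rho$.

Put $\alpha(f)=\Phi(f^*f)-\rho(f)^*\rho(f)$. Suppose that $f=ef(1-e)$ for a diagonal projection $e$. Compressing Kadison's inequality $\Phi(x^2)\ge\Phi(x)^2$ for $x=f+f^*$ by $\rho(1-e)$ gives $\alpha(f)\ge0$. In general $\alpha(f)=\alpha(f-E(f))$. By Theorem~\ref{mss}(2), $f-E(f)$ is a norm limit of sums $f'=\sum e_if(1-e_i)$, and $\alpha(f')=\sum\alpha(e_if(1-e_i))\ge0$.
\end{proof}

Let $\pi:\cal B\to B(\cal K)$ be a unital $*$-representation. We call $Q\in B(\cal K)$ \emph{monotone} if $0\le Q\le1$ and $\pi(f)^*Q\pi(f)\le Q$ for every contraction $f\in\cal T$. Such a $Q$ commutes with the image of the diagonal.

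\begin{prop}\label{model}
Let $W\in M_d(\cal T)$. If $\Re\big((1\otimes Q)\pi_d(W)\big)\ge0$ for every $\pi$ and every monotone $Q$, then $\Re\rho_d(W)\ge0$ for every representation $\rho$ of $\cal T$.
\end{prop}

\begin{proof}
Given $h_1,\dots,h_d$, let $\pi$ be the direct sum of the GNS representations of the functionals $\inp{\Phi(\cdot)h_i}{h_i}$, with cyclic vectors $\xi_i$. Let $\cal M$ be the closure of $\sum\pi(\cal T)\xi_i$. By Lemma~\ref{ext}, $X\pi(f)\xi_i=\rho(f)h_i$ defines a bounded module map on $\cal M$. The formula
\[\inp{Q_R\xi}{\xi}=\inf_{m\in\cal M}\big(\norm{Xm}^2+R\norm{\xi-m}^2\big)\]
defines an operator $Q_R$, and $Q_R/R$ is monotone. For $\xi\in\cal M$ this quantity tends to $\norm{X\xi}^2$ as $R\to\infty$. By polarization, $\inp{Q_R\pi(f)\xi_j}{\xi_i}\to\inp{\rho(f)h_j}{h_i}$.
\end{proof}

\section{Flat Operators and Tight Representations}

For each $j$, partition $\bb N$, or a finite initial segment of it, into intervals. A single interval is allowed. Let $\cal B_j$ be the corresponding algebra of block diagonal operators, and let $\cal A_j$ consist of its upper triangular elements. Let $\bA\subseteq\bB$ be the ultraproducts along a free ultrafilter. The map $E$ acts on $\bB$ coordinatewise. Call $x\in\bB$ \emph{flat} if $E(x^*x+xx^*)=0$. The set $\Delta=\bA\cap\bA^*$ is a $C^*$-algebra, and $\Delta_0=\Delta\cap\ker E$ is an ideal of $\Delta$ whose elements are flat.

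Part (1) below adapts the familiar construction of nearly positive elements as roots of accretive ones; compare~\cite{BR}.

\begin{lemma}\label{flat}
\begin{enumerate}
\item If $x_1,\dots,x_k\in\bB$ and $E(x_i^*x_i)=0$, there is a positive contraction $r\in\Delta_0$ with $x_ir=x_i$ for all $i$.
\item If $r=r^*\in\Delta_0$ and $n\ge1$, there are diagonal projections $e_1,\dots,e_n\in\bB$ with sum $1$ such that $re_ir=r^2/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After scaling, represent $\sum x_i^*x_i$ by positive contractions $y_j$ with $E(y_j)\le\epsilon_j$, where $0<\epsilon_j\to0$ along the ultrafilter. Choose $\gamma_j\in(0,1)$ and $L_j>0$ with $\gamma_j\to0$, $L_j\to\infty$ and $L_j(2\epsilon_j)^{\gamma_j}\to0$. We drop the index $j$.

Suppose first that $y$ is a finite matrix. Let $f$ be the upper triangular matrix with real diagonal and $\Re f=\epsilon+y$, and put $o=(1+Lf^\gamma)^{-1}$. The numerical ranges of $f^\gamma$ and $o$ lie in the sector $|\arg z|\le\gamma\pi/2$. Thus $\norm o\le1$ and $\norm{o-o^*}\le\gamma\pi$. Also $0\le E(1-o)\le L(2\epsilon)^\gamma$. The integral formula for $f^\gamma$ and the inequality $\Re\big((s+f)^{-1}\big)\le(s+\Re f)^{-1}$ give $\Re(f^\gamma)\ge(\Re f)^\gamma\ge y$. Since $\Re o=o^*(1+L\Re(f^\gamma))o$, we get $o^*yo\le1/L$.

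For infinite $y$, the matrices $o$ obtained from the initial finite sections of $y$ are the sections of one operator, and it satisfies the same estimates. It is block diagonal if $y$ is. Take $r=(1-o_j)$.

(2) By (1) there is a positive contraction $s\in\Delta_0$ with $rs=r$. Theorem~\ref{mss}(1), applied coordinatewise to $s^2$, gives $e_i$ with $se_is\le1/n$. Hence $re_ir\le r^2/n$, and summing over $i$ shows that equality holds.
\end{proof}

For the rest of this section $\cal B_j=\cal B$. A functional on $\bB$ is \emph{internal} if it is given by a bounded sequence of functionals on $\cal B$. The internal functionals form a norm closed subspace of $\bB^*$. A diagonal argument gives the following principle.

\begin{itemize}
\item[(I)] Let $S_1\supseteq S_2\supseteq\cdots$ be bounded subsets of $\cal B$. Suppose that an internal functional $\psi$ vanishes at $(x_j)$ whenever $x_j\in S_{n(j)}$ and $n(j)\to\infty$ along the ultrafilter. Then the supremum of $|\psi|$ over the ultrapower of $S_n$ tends to $0$ as $n\to\infty$.
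\end{itemize}

We call a representation $\rho$ of $\cal T$ \emph{tight} if for all vectors $h,k$ and all $\eta>0$ there is $\delta>0$ such that $|\inp{\rho(ab)h}{k}|\le\eta$ whenever $a,b\in\cal T$ are contractions with
\[\min(\norm{E(a^*a)},\norm{E(bb^*)})\le\delta.\]
The next proof is suggested by the conditioning of a Gaussian Markov process. Its first part merges several vectors into one, as in Smith's work on module maps~\cite{Sm}.

\begin{thm}\label{tight}
Let $\rho$ be a representation of $\cal T$. There are a tight representation $\rho'$ and an operator $T$ such that $\rho-T^*\rho'(\cdot)T$ extends to a completely positive map on $\cal B$.
\end{thm}

\begin{proof}
Take $\Phi$ from Lemma~\ref{ext}. We pass to the ultrapowers of $\rho$ and $\Phi$, keeping their names, and write $\cal H$ for the ultrapower of the Hilbert space.

\emph{Step 1. The map $\Phi$ is a $\Delta_0$-bimodule map.} Write $v\circ x=vx+xv$. Kadison's inequality for $v+tx$, with $v\in\Delta$ and $x\in\bB$ self-adjoint and $t\to0$, gives $\Phi(v\circ x)=\rho(v)\circ\Phi(x)$. By linearity this holds for all $v\in\Delta$ and $x\in\bB$. If $k=[v,v']$ with $v,v'\in\Delta$, then $[k,x]=v\circ(v'\circ x)-v'\circ(v\circ x)$. So $\Phi(kx)=\rho(k)\Phi(x)$ and $\Phi(xk)=\Phi(x)\rho(k)$. For $r$ and $e_i$ as in Lemma~\ref{flat}(2),
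\[\Big\|r^2-\sum_i[re_i,e_ir]\Big\|=\Big\|\sum_ie_ir^2e_i\Big\|\le\norm r^2/n .\]
Thus commutators span a dense subspace of $\Delta_0$, and the claim follows.

\emph{Step 2. Construction of $\rho'$.} Give the algebraic tensor product $\bB\otimes\cal H$ the Hermitian form $\inp{x\otimes h}{y\otimes k}=\inp{\Phi(y^*x)h}{k}$. Modulo the kernel of the form, $xv\otimes h=x\otimes\rho(v)h$ for $v\in\Delta_0$. Let $\cal H_1$ be the linear span of $\rho(\Delta_0)\cal H$. We claim that the form is nonnegative at
\[\xi=y\otimes h+\sum_{i=1}^nx_i\otimes k_i\qquad(h\in\cal H,\ k_i\in\cal H_1).\]
By continuity, and by adding a term to the sum, we may assume $h\perp\cal H_1$. By Lemma~\ref{flat}, choose a positive $r\in\Delta_0$ with $\rho(r)k_i=k_i$. Put $v_i=\sqrt n\,e_ir$, so that $v_i^*v_l=\delta_{il}r^2$, and choose $s\in\Delta_0$ with $sv_i=v_i$. Modulo the kernel,
\[\xi=\Big(y(1-s)+\sum x_iv_i^*\Big)\otimes\Big(h+\sum\rho(v_i)k_i\Big),\]
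so the claim follows from the positivity of $\Phi$.

Let $\cal L$ be the Hilbert space obtained from $\bB\otimes\cal H_1$, and let $\sigma$ be the $*$-representation of $\bB$ on $\cal L$ by left multiplication. By the claim, there is a contraction $w:\cal H\to\cal L$ with $\inp{wh}{\zeta}=\inp{1\otimes h}{\zeta}$ for $\zeta\in\bB\otimes\cal H_1$, and $\norm{\sigma(y)wh}^2\le\inp{\Phi(y^*y)h}{h}$. So $\Phi-w^*\sigma(\cdot)w$ is positive. Write it as $T\Phi'(\cdot)T$, where $T=(1-w^*w)^{1/2}$ and $\Phi'$ is a unital positive map into the operators on $\cal H'=\overline{T\cal H}$. Put $\rho'=\Phi'|_{\bA}$. It is contractive. It vanishes on $\Delta_0$, since $v\otimes h\in\cal L$ for $v\in\Delta_0$.

\emph{Step 3. The space $(\bA+\bA^*)\otimes\cal H_1$ is dense in $\cal L$.} Let $\zeta\in\cal L$ be orthogonal to it, and let $k\in\cal H_1$ and $x=x^*\in\bB$. For small $\epsilon>0$, let $c^*c=1+\epsilon x$ be the coordinatewise Cholesky factorization. Then
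\begin{equation}\label{chol}
c^*-c^{-1}=\epsilon xc^{-1}.
\end{equation}

Suppose first that $x$ is flat. The maximal row norm of the right side of \eqref{chol} then tends to zero along the ultrafilter. Taking the upper triangular part, we see that the same holds for $1-c^{-1}$, and hence for $c-1$. By Lemma~\ref{flat}(1), $c-1=r(c-1)$ for some $r\in\Delta_0$. So $k'=\rho(c)k\in\cal H_1$, and $xc^{-1}\otimes k'\perp\zeta$ by \eqref{chol}. Moreover
\[\norm{c^{-1}\otimes k'-1\otimes k}^2=\inp{\Phi((cc^*)^{-1})k'}{k'}-\norm k^2=O(\epsilon).\]
Hence $x\otimes k\perp\zeta$ for flat $x$. Since $\Delta_0\bB\Delta_0$ consists of flat elements, it follows that $\sigma(\Delta_0)\zeta=0$.

By Lemma~\ref{flat}(1), the internal functional $\inp{\sigma(\cdot)\zeta}{\zeta}$ therefore vanishes at each $y\ge0$ with $E(y)=0$. Now let $x=x^*$ be arbitrary. Since $\norm{c^{\pm1}}\le1+O(\epsilon)$ and $E(c)\ge0$, we have $E(|c^{-1}-1|^2)=O(\epsilon)$. So (I) gives $\sigma(c^{-1})\zeta\to\zeta$ as $\epsilon\to0$. The adjoint of \eqref{chol} shows that $x\otimes k\perp\sigma(c^{-1})\zeta$. Thus $\zeta=0$.

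\emph{Step 4. The map $\rho'$ is multiplicative.} The completion of $1\otimes\cal H+\bB\otimes\cal H_1$ is $\cal L\oplus\cal H'$, with $1\otimes h$ corresponding to $(wh,Th)$. The vector
\[[x,h]=(\sigma(x)wh,\Phi'(x)Th)\]
has the same inner products with $1\otimes\cal H+\bB\otimes\cal H_1$ as $x\otimes h$ does. For $f\in\bA$, the tensor $f\otimes h-1\otimes\rho(f)h$ is orthogonal to $\bA^*\otimes\cal H$, and $f^*\otimes h-1\otimes\rho(f)^*h$ is orthogonal to $\bA\otimes\cal H$. Let $N$ and $N_*$ be the closed spans of these two kinds of tensor with $h\in\cal H_1$. By Step~3,
\[\cal L\oplus\cal H'=N\oplus(1\otimes\cal H)\oplus N_*.\]
Hence $[g,h]\in1\otimes\rho(g)h+N$ and $[f^*,k]\in1\otimes\rho(f)^*k+N_*$ for all $f,g\in\bA$ and $h,k\in\cal H$. Taking the inner product gives
\[w^*\sigma(fg)w+T\rho'(f)\rho'(g)T=\rho(fg),\]
so $\rho'(f)\rho'(g)=\rho'(fg)$.

By Lemma~\ref{flat}(1), $\rho'(ab)=0$ whenever $a,b\in\bA$ and $E(a^*a)=0$ or $E(bb^*)=0$. The matrix coefficients of $\Phi'$ are norm limits of internal functionals, so (I) shows that $\rho'|_{\cal T}$ is tight. Finally, restrict $T$ and $w$ to the original Hilbert space.
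\end{proof}

\section{A Calculus for Monotone Operators}

Fix $\pi$ and a monotone $Q$. We embed each separable Hilbert space $\cal E$ in $\ell^2$ and put $\cal K(\cal E)=\pi(P_{\cal E})\cal K$. Bounded operators between such spaces then act between the spaces $\cal K(\cal E)$, and we omit $\pi$ from the notation.

The basic example of a monotone operator is the projection $P_{[e,\infty)}$, and it helps to think of $Q$ as this projection for an unknown time $e$. We shall see that certain operators built from $Q$ are positive whenever they are positive in all these examples.

A \emph{host family} $\cal Z$ is a family of pairwise disjoint finite subsets of $\bb N$, called \emph{hosts}, whose cardinalities are powers of two. Write $Z\prec Z'$ if $\max Z<\min Z'$, and let $-\infty\prec Z\prec\infty$. Hosts and the symbols $\pm\infty$ are called \emph{times}. Put $\cal B_{\cal Z}=\prod_{Z\in\cal Z}B(\ell^2(Z))$. This algebra need not be amenable, but $Q$ can still be averaged into its commutant.

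\begin{lemma}\label{avg}
The weak* closed convex hull of the operators $w^*Qw$, with $w$ unitary in $\cal B_{\cal Z}$, contains an operator $Q_{\cal Z}$ that commutes with $\cal B_{\cal Z}$.
\end{lemma}

\begin{proof}
Let $N$ be a power of two. Let $w$ shift each host $Z$ cyclically by $\max(1,|Z|/N)$ places, and put $Q_N=\frac1N\sum_{j=1}^Nw^{*j}Qw^j$. This commutes with $w$ and with the diagonal, and hence with the part of $\cal B_{\cal Z}$ where $|Z|\le N$.

Cut each larger host into $N$ consecutive pieces of equal size. The remaining part of $\cal B_{\cal Z}$ becomes $M_N(\cal C)$ for a $C^*$-algebra $\cal C$. There $Q=\operatorname{diag}(T_1,\dots,T_N)$ and $Q_N=1\otimes T$, where $T=\frac1N\sum T_j$. If $u\in\cal C$ is unitary, then $e_{j,j+1}\otimes u\in\cal T$, so $u^*T_ju\le T_{j+1}$. Hence $u^*Tu\le T+1/N$ for all such $u$, and so $\norm{[T,x]}\le\norm x/N$ for $x\in\cal C$. By Lemma~\ref{haag}, $\norm{[Q_N,x]}\le4N^{-1/2}\norm x$ for $x\in\cal B_{\cal Z}$. Let $Q_{\cal Z}$ be a weak* cluster point of $(Q_N)$.
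\end{proof}

We fix one such $Q_{\cal Z}$ for each $\cal Z$. It agrees with $Q$ on the union of the one-point hosts. A \emph{timing} $\tau$ of $\cal E$ over $\cal Z$ is an orthogonal decomposition
\[\cal E=E_{-\infty}\oplus\bigoplus_{Z\in\cal Z}E_Z\oplus E_\infty,\qquad \sup_Z\frac{\dim E_Z}{|Z|}<\infty.\]
Choose finitely many $v_i:\cal E\to\ell^2$ with $v_iE_Z\subseteq\ell^2(Z)$, such that $\sum v_i^*v_i$ is the projection onto $\bigoplus_{Z\in\cal Z}E_Z$. Put
\[Q_\tau=\sum_iv_i^*Q_{\cal Z}v_i+P_{E_\infty}.\]
Order $\cal Z$ by least elements. For $e\in\cal Z\cup\{\infty\}$, let $P_\tau(e)$ be the projection onto the sum of the spaces with time at least $e$. The \emph{path} of a finite sum $\sum b_i^*Q_{\tau_i}c_i$, with all $\tau_i$ over $\cal Z$, is the function $Y(e)=\sum b_i^*P_{\tau_i}(e)c_i$.

\begin{lemma}\label{calc}
\begin{enumerate}
\item If $\tau,\tau'$ are timings over $\cal Z$ and $b$ preserves times, then $bQ_\tau=Q_{\tau'}b$. In particular $Q_\tau$ does not depend on the $v_i$.
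\item The operator $\sum b_i^*Q_{\tau_i}c_i$ depends only on its path $Y$. We denote it by $\lambda(Y)$.
\item Let $\tau,\tau'$ be timings, possibly over different families, in which the space at each host $Z$ has dimension at most $|Z|$. Let $f$ be a contraction that vanishes on $E_{\pm\infty}$ and maps each $E_Z$ into the sum of the $E'_{Z'}$ over hosts $Z'\prec Z$. Then $f^*Q_{\tau'}f\le Q_\tau$.
\item Let $\tau,\tau'$ assign times to the vectors $\xi$ of one orthonormal basis, with $\tau(\xi)\prec\tau'(\xi)$. Equality is also allowed if the host families are the same. Then $Q_\tau\le Q_{\tau'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $v_l'bv_i^*$ lies in $\cal B_{\cal Z}$, and so commutes with $Q_{\cal Z}$.

(2) Using a direct sum of timings, it is enough to consider one term $b^*Q_\tau c$ with zero path. At each time other than $-\infty$, the components of $b$ and $c$ have orthogonal ranges. Let $p$ be the projection onto the closed span of the ranges of these components of $c$. By (1), $b^*Q_\tau c=b^*Q_\tau pc=b^*pQ_\tau c=0$.

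(3) We may assume that the spaces at the hosts lie in the corresponding $\ell^2(Z)$. For unitaries $w\in\cal B_{\cal Z}$ and $w'\in\cal B_{\cal Z'}$ we have $w'fw^*\in\cal T$, so $f^*w'^*Qw'f\le w^*Qw$. Now average over $w$ and over $w'$.

(4) Vectors with equal times or with an infinite time cause no difficulty, because $0\le Q_\tau\le1$. Divide the others into finitely many sets, on each of which both timings satisfy the dimension condition in (3). By (1) the spans of these sets reduce both operators, and (3) applies with $f=1$.
\end{proof}

A \emph{bar} is a path $y\chi_{(t,t']}$ with $y\ge0$ and $t\preceq t'$. Consider a sum $Y$ of bars for which $\sum y$ is bounded, and for which the total rank of the bars with an end at a host $Z$ is $O(|Z|)$. Then $\lambda(Y)\ge0$ by (4).

A \emph{layer} is a countable family of \emph{nodes}. A node consists of times $t_0\preceq t_1\preceq\dots\preceq t_n$ and finite-dimensional spaces $E_1,\dots,E_n$, which may be zero. We call $(t_{j-1},t_j]$ the \emph{slot} of $E_j$, and write $P_j$ for the projection onto $E_j$. Let $\cal E$ be the direct sum of all these spaces over all nodes. We require that giving $E_j$ the time $t_0$, $t_{j-1}$, $t_j$ or $t_n$ defines four timings of $\cal E$. Let $\Pi_+,\Pi_0,\Pi_-\ge0$ be the successive differences of the four operators $Q_\tau$.

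Let $\cal T(\cal E)$ be the algebra of operators that preserve each node and are block upper triangular on it. Write $f\in\cal T(\cal E)$ as $f_0+f_1$, where $f_0$ is the block diagonal part, and define an operator on $\cal K(\cal E)^3$ by
\begin{equation}\label{psi}
\Psi(f)=\begin{bmatrix}\Pi_+f&0&0\\ \Pi_0f_1&\Pi_0f_0&0\\ f_1\Pi_+-(\Pi_++\Pi_0)f_1&f_1\Pi_0&f\Pi_-\end{bmatrix}.
\end{equation}
On a given node, and for $e$ in its $j$th slot, the paths of $\Pi_+,\Pi_0,\Pi_-$ take the values $P_{>j},P_j,P_{<j}$. By triangularity, the path of $\Psi(f)$ there equals
\begin{equation}\label{path}
\Gamma_j^*f\Gamma_j,\qquad\text{where }\Gamma_j=\begin{bmatrix}P_{>j}&P_j&P_{<j}\end{bmatrix}.
\end{equation}
It vanishes on that node for $e\notin(t_0,t_n]$.

A layer is \emph{regular} if the times in each node are distinct, each host occurs in at most two nodes, and the slots carry integer weights $m_j\ge0$ with the following properties.
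\begin{itemize}
\item[(R1)] There is a constant $C$ such that, in every node, $m_j+m_{j+1}\le C|t_j|$ for $0<j<n$, and $\sum m_j\le C|t|$ for each host $t\in\{t_0,t_n\}$.
\item[(R2)] A second host family contains hosts $t_j\prec t_j^+\prec t_{j+1}^-\prec t_{j+1}$ for $1\le j\le n-2$, different for different nodes, with $64|t_j^\pm|\ge m_j+m_{j+1}$.
\end{itemize}
The constants in the next two results do not depend on the constant in (R1), and this will be important.

\begin{lemma}\label{low}
There is an absolute constant $\kappa>0$ with the following property. If the layer is regular, $\dim E_j\le\kappa m_j$ for all slots, and $f\in\cal T(\cal E)$ is accretive, then $\Re\Psi(f)\ge0$.
\end{lemma}

\begin{proof}
All constructions are carried out in each node, with uniform bounds. By polarizing the terms of \eqref{psi}, write
\begin{equation}\label{xy}
\Re\Psi(f)=x^*Q_\tau x-y^*Q_\tau y.
\end{equation}
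Here $x$ and $y$ have components $x_j,y_j$ in a space $F_j$ with time $t_j$. For $0<j<n$ we have $\dim F_j\le r_j:=C_1\kappa(m_j+m_{j+1})$, where $C_1$ is absolute. Let $Y_j$ be the value of the path $Y$ on the $j$th slot. Then $Y_j\ge0$ by \eqref{path}, and $Y_j-Y_{j+1}=x_j^*x_j-y_j^*y_j$ has rank at most $2r_j$.

We first remove the jumps at $t_0$ and $t_n$. Suppose that $0\le U\le A$, $A'\ge0$ and $\rank(A-A')\le r$. Then $U-A'$ has at most $r$ positive eigenvalues. Diagonalize $U$ and $A'$ by one congruence and take the entrywise minimum. This gives $U'\ge0$ with $U'\le U$, $U'\le A'$ and $\rank(U-U')\le r$. Starting from $U_n=Y_n$, we obtain in this way $0\le U_1\le\dots\le U_n$ with $U_j\le Y_j$ and $\rank(U_{j+1}-U_j)\le2r_j$. The path $U$ is a sum of bars ending at $t_n$, and $\lambda(U)\ge0$ by (R1). In the same way we subtract from $Y-U$ a sum of bars starting at $t_0$, with jumps of rank at most $4r_j$. Append the square roots of all these jumps to the $x_j$ and $y_j$.

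We are left with a path, again called $Y$, with $Y_j\ge0$ and $Y_1=Y_n=0$. The operator $\lambda(Y)$ has the form of the right side of \eqref{xy}, with components only for $0<j<n$ and with $\dim F_j\le7r_j$. Choose $\kappa=1/(448C_1)$, so that $\dim F_j\le|t_j^\pm|$.

Since $Y_j+y_j^*y_j=Y_{j+1}+x_j^*x_j$, there is a contraction that sends $(Y_{j+1}^{1/2}\xi,x_j\xi)$ to $(Y_j^{1/2}\xi,y_j\xi)$. Composing these for $j=n-1,\dots,1$ gives a block upper triangular contraction $\theta$ on $\bigoplus F_j$ with $y=\theta x$. It is enough to prove positivity after multiplying $y$ and $\theta$ by a constant less than $1$, so assume $\norm\theta<1$. Let $\theta_0$ be the block diagonal part of $\theta$, and put
\[v=(1-\theta_0^*\theta_0)^{-1/2}(x-\theta_0^*y),\qquad u=(1-\theta_0\theta_0^*)^{-1/2}(y-\theta_0x).\]
Then $v_j^*v_j-u_j^*u_j=x_j^*x_j-y_j^*y_j$, so $\lambda(Y)=v^*Q_\tau v-u^*Q_\tau u$. Also $u=\theta'v$, where the M\"obius transform
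\[\theta'=(1-\theta_0\theta_0^*)^{-1/2}(\theta-\theta_0)(1-\theta_0^*\theta)^{-1}(1-\theta_0^*\theta_0)^{1/2}\]
is a strictly block upper triangular contraction. Let $\tau^\pm$ give $F_j$ the time $t_j^\pm$, where $t_1^-=-\infty$ and $t_{n-1}^+=\infty$. By Lemma~\ref{calc}(3) and (4),
\[u^*Q_\tau u\le u^*Q_{\tau^+}u\le v^*Q_{\tau^-}v\le v^*Q_\tau v.\qedhere\]
\end{proof}

\begin{thm}\label{thin}
For $d\ge1$ and $0<c<1$ there is $\epsilon=\epsilon(d,c)>0$ with the following property. Consider a regular layer whose nonzero weights are at least $1/\epsilon$, with $\dim E_j\le dm_j$. Let $W=W_0+W_1\in\cal T(\cal E)$ satisfy $\norm W\le1$, $\Re W\ge c$ and
\[\norm{P_jW_1}_2^2+\norm{W_1P_j}_2^2\le\epsilon m_j\]
for all slots. Then $\Re\Psi(W)\ge0$.
\end{thm}

\begin{proof}
Suppose not, and take a sequence of counterexamples with $\epsilon\to0$. The operator $Q$ may vary along the sequence.

By Lemma~\ref{calc}(1), $\Psi$ is a bimodule map over the block diagonal operators. So we may discard the imaginary part of $W_0$ and conjugate by $(\Re W_0)^{-1/2}$. Then $W=1+V$, with $\norm V\le2/c$ and $\Re W\ge c$, and $\epsilon$ is replaced by $\epsilon/c^2$. Enlarge $E_j$ to dimension $dm_j$, extending $V$ by zero. Choose a basis of $E_j$ in which $P_j(V^*V+VV^*)P_j$ has constant diagonal, and order all basis vectors node by node and slot by slot. Then $\norm{E(V^*V+VV^*)}\to0$.

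Let $\widehat{\cal K}=\cal K_+\oplus\cal K_0\oplus\cal K_-$ be the Hilbert space obtained from $\cal K(\cal E)^3$ and the positive form $\Psi(1)$. Call a diagonal projection $p$ \emph{small} if $\rank(pP_j)\le\kappa m_j/2$ for all slots. By Lemma~\ref{low}, applied to $p\cal E\oplus p\cal E$, the map $\Psi$ preserves accretivity of $2\times2$ matrices over $p\cal T(\cal E)p$. In particular $\Psi(pfp)$ defines an operator on $\widehat{\cal K}$ with numerical radius at most $\norm f$. Fix $n\ge12d/\kappa$. For small $\epsilon$ there are diagonal projections $p_1,\dots,p_n$ with sum $1$, any three of which lie under a small projection. Hence $\Psi$ defines a unital map into $B(\widehat{\cal K})$ of norm at most $2n^2$.

Pass to ultraproducts, keeping the notation. Let $\mathbf S$ be the ultraproduct of the algebras $\cal T(\cal E)$. We use Section~3 with the nodes as blocks. Thus $\Delta\subseteq\bA\subseteq\mathbf S$, and $V$ is flat.

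We claim that $\Psi$ is a $\Delta$-bimodule map. For small $p$, it extends from $p\mathbf Sp$ to a $2$-positive map on the operator system $p(\mathbf S+\mathbf S^*)p$. Cutting by the $p_i$ shows that $\Psi$ preserves adjoints on $\Delta$. As \eqref{psi} is triangular, $\Psi(v)$ is diagonal for $v\in\Delta$. The three diagonal entries of $\Psi$ are multiplicative: on $\cal K_+$ and $\cal K_0$ they are induced by $f$ and $f_0$, and on $\cal K_-$ the adjoint is induced by $f^*$. So $\Psi|_\Delta$ is a $*$-homomorphism. If $v\in p\Delta p$ and $0\le z\le p$ in the operator system, then
\[0\le\begin{bmatrix}z&zv\\v^*z&v^*zv\end{bmatrix}\le\begin{bmatrix}p&v\\v^*&v^*v\end{bmatrix}.\]
The image of the right side annihilates each vector $(-\Psi(v)\zeta,\zeta)$, so the image of the middle term does too. Thus $\Psi(zv)=\Psi(z)\Psi(v)$. Linearity, adjoints and cutting by the $p_i$ now give the claim.

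Let $q$ be the projection onto the vectors whose coordinates are constant in each $E_j$. It is flat, since the nonzero weights tend to infinity. By Lemma~\ref{flat}, choose a positive contraction $r\in\Delta_0$ with $rV=Vr=V$ and $qr=q$, and a diagonal projection $e$ with $rer=r^2/n$. Then $qeq=q/n$. This says that $e$ has relative rank tending to $1/n$, uniformly over the nonzero $E_j$. So $e$ is small.

Put $v=\sqrt n\,er\in\Delta$ and $f=1-c+V$. Then $vfv^*$ is an accretive element of $e\mathbf Se$, so $\Re\Psi(vfv^*)\ge0$. Since $v^*(vfv^*)v=(1-c)r^4+V$, the claim gives
\[\Re\Psi(V)\ge-(1-c)\Psi(r)^4\ge-(1-c).\]
Thus $\Re\Psi(W)\ge c$ in the ultraproduct, which is impossible for a sequence of counterexamples.
\end{proof}

\section{Representations of the Triangular Algebra}

Until Theorem~\ref{main}, we fix $W\in M_d(\cal T)$ with $\norm W\le1$ and $\Re W\ge c$, where $0<c<1$. We regard $W$ as a triangular matrix with entries $W_{st}\in M_d$, and we assume that it is block diagonal for a partition of $\bb N$ into finite intervals $\Lambda$. Take $\epsilon$ from Theorem~\ref{thin} and a power of two $M\ge\max(4,2d/\epsilon)$. No constant below depends on $\Lambda$.

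We treat each $\Lambda$ separately, and regard it as an initial segment of a \emph{root} interval whose length is a power of two, at least $M$. Dyadic intervals are taken relative to the root. Put $\nu(s,t)=\norm{W_{st}}_2^2+\norm{W_{ts}}_2^2$ for $s,t\in\Lambda$, and $\nu(s,t)=0$ otherwise. We view $\nu$ as a measure on pairs. Note that $\sum_t\nu(s,t)\le2d$.

\begin{lemma}\label{tree}
There is a tree $\cal F$ of dyadic intervals, starting at the root and ending at the singletons, in which each member $I'$ with more than one point has one of three types.
\begin{itemize}
\item \emph{Terminal:} $|I'|=M$, and its children are its singletons.
\item \emph{Halved:} $|I'|>M$, and its children are its two halves.
\item \emph{Thin:} its children partition it and are terminal or halved, the lengths of adjacent children differ by a factor of at most $2$, and each child $I$ satisfies
\begin{equation}\label{good}
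\nu(I\times(I'\setminus I))\le\epsilon|I|.
\end{equation}
\end{itemize}
Moreover $\sum\{|I|:I\in\cal F,\ I\subseteq J\}\le C|J|$ for every interval $J$.
\end{lemma}

\begin{proof}
We subdivide a \emph{starting} interval $I'$, the first of which is the root. Select $I'$, and proceed by decreasing length. A selected interval $J$ is \emph{split}, meaning that both halves are selected, if $|J|>M$, both halves satisfy \eqref{good}, and each neighbour $J\pm|J|$ that lies in $I'$ is selected. The selected intervals that are not split are the \emph{leaves}. They partition $I'$ and satisfy \eqref{good}. The neighbours of the parent of a leaf are selected, so adjacent leaves have lengths within a factor $2$. Put $I'$ and its leaves in $\cal F$. Leaves of length $M$ are terminal. Longer leaves are halved, and their halves are new starting intervals. If $I'$ is not itself a leaf, it is thin.

Suppose that $J$ is a leaf with $|J|>M$, both of whose halves satisfy \eqref{good}. Then a neighbour of $J$ is not selected, and the parent of that neighbour is a leaf of length $2|J|$ adjacent to $J$. Repeating this, we reach a leaf $J^*$ with a half $I$ that violates \eqref{good}, and $J$ lies in the threefold dilate of $J^*$. So the leaves longer than $M$ have total length at most $6\epsilon^{-1}\sum\nu(I\times(I'\setminus I))$, summed over such halves $I$. These sets of pairs are disjoint, also for different starting intervals. Hence the halved members of all generations inside a starting interval $I'$ have total length at most $12d|I'|/\epsilon$. Every member inside $I'$ is $I'$ itself, a halved member, a half of one, a terminal member or a singleton. The last assertion follows for members $J$ of $\cal F$, and then for all $J$ by considering the maximal members inside $J$.
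\end{proof}

We regard the endpoints of intervals as half-integers and call them \emph{cuts}. For a cut $\gamma$, let $m(\gamma)$ be the greatest length of a member of $\cal F$ with endpoint $\gamma$. Distinct cuts satisfy
\begin{equation}\label{sep}
|\gamma-\gamma'|\ge\min(m(\gamma),m(\gamma')).
\end{equation}
For an interval $J$ in the root, put
\[g_J(t)=\sum_\gamma\log^+\frac{2\min(m(\gamma),|J|)}{|t-\gamma|}.\]
Let $g$ be the integer part of $g_{\rm root}$. It is a function of bounded lower oscillation in the sense of Coifman and Rochberg~\cite{CR}.

\begin{lemma}\label{blo}
There is $C_0$ such that for every interval $J$ in the root and every $t\in J$,
\[\frac1{|J|}\sum_{s\in J}g(s)\le\min_Jg+C_0,\qquad g_J(t)\le g(t)-\min_Jg+C_0.\]
\end{lemma}

\begin{proof}
Since $g_J\ge0$, both inequalities follow if $g_J$ has bounded average on $J$ and $g_{\rm root}-g_J$ has bounded oscillation on $J$.

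Only cuts within distance $2|J|$ of $J$ contribute to $g_J$ on $J$, and the term for $\gamma$ has sum $O(\min(m(\gamma),|J|))$. By Lemma~\ref{tree}, the cuts with $m(\gamma)\le|J|$ contribute $O(|J|)$ in total. By \eqref{sep}, there are boundedly many others. Next,
\[g_{\rm root}(t)-g_J(t)=\sum_{m(\gamma)>|J|}\log^+\frac{2m(\gamma)}{\max(|t-\gamma|,2|J|)}.\]
Consider the cuts for which $\max(\operatorname{dist}(\gamma,J),2|J|)$ lies between $2^k|J|$ and $2^{k+1}|J|$. Their terms have oscillation at most $2^{-k}$ on $J$, and vanish on $J$ unless $m(\gamma)\ge2^{k-1}|J|$. By \eqref{sep}, there are boundedly many such terms for each $k$.
\end{proof}

Let $1\le x\le L$ be integers. For each $a\equiv x\pmod L$ and each maximal subinterval of some $\Lambda$ on which $g\ge a$, the points of that subinterval where $g<a+L$ form a \emph{class} of \emph{height} $a$. The nonempty classes $S$ partition $\bb N$. Put $W_{L,x}=\sum_SP_SWP_S$.

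\begin{prop}\label{decouple}
If $\rho$ is tight, then $\frac1L\sum_{x=1}^L\rho_d(W_{L,x})\to\rho_d(W)$ in the weak operator topology as $L=\ell^2\to\infty$.
\end{prop}

\begin{proof}
Let $b\in\cal T$ be one of the $d^2$ entries of $W-\frac1L\sum_xW_{L,x}$, so that $\norm b\le2$. It is obtained from a contraction by multiplying the $(s,t)$ entry by $\min(1,\partial/L)$, where
\[\partial=\max(g(s),g(t))-\min_{[s,t]}g.\]
On each $\Lambda$, split $b=b^++b^-+b^0$. Here $b^+$ has the entries with $g(s)-\min_{[s,t]}g\ge\ell$, $b^-$ has the other entries with $\partial\ge\ell$, and $b^0$ has the rest. The rows and columns of $b^\pm$ have norm at most $1$, and those of $b^0$ have norm at most $1/\ell$.

The operator norms of these pieces need not be bounded, and we correct this first. Put $y=b^{0*}b^0+b^{+*}b^++b^-b^{-*}$, so that $E(y)\le3$. On each $\Lambda$ let $f$ be upper triangular with real diagonal and $\Re f=y$, and put $o=(1+f/R^2)^{-1}$ for $R\ge1$. Then $o\in\cal T$ is a contraction, and
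\[\Re o=o^*(1+y/R^2)o=o(1+y/R^2)o^*.\]
So $b^0o$, $b^+o$ and $ob^-$ have norm at most $R$. Both $(1-o)^*(1-o)$ and $(1-o)(1-o)^*$ are dominated by $1-\Re o$, whose diagonal is at most $3/R^2$. By tightness, a given matrix coefficient of $\rho$ is small at $b-obo=(1-o)b+ob(1-o)$ when $R$ is large, uniformly in $\ell$. It remains to treat $obo$ for fixed $R$.

For each nonzero row $s$ of $b^+$, let $s'$ be the first point to the right of $s$ with $g(s')\le g(s)-\ell$. By Lemma~\ref{blo}, an interval $J\subseteq\Lambda$ contains at most $C_0|J|/\ell$ of the intervals $[s,s']$. By Hall's marriage theorem, there are pairwise disjoint sets $G_s\subseteq[s,s']$ with $n=\lfloor\ell/C_0\rfloor$ points each. Define a partial isometry by $u\delta_s=n^{-1/2}\sum_{t\in G_s}\delta_t$ for these $s$, and $u\delta_s=0$ otherwise. Then $u^*$ and $ub^+$ are upper triangular, $u^*ub^+=b^+$, and $E(uu^*)\le1/n$. Working to the left of the columns of $b^-$, we find in the same way a partial isometry $v\in\cal T$ such that $b^-v^*$ is upper triangular, $b^-v^*v=b^-$ and $E(vv^*)\le1/n$. Now
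\[obo=o\cdot(b^0o)+(ou^*)\cdot(ub^+o)+(ob^-v^*)\cdot(vo).\]
All six factors lie in $\cal T$ and have norm at most $R$. The rows of $b^0o$ and $vo$, and the columns of $ou^*$, tend uniformly to zero as $\ell\to\infty$. So tightness applies to each term.
\end{proof}

\begin{prop}\label{finite}
We have $\Re\rho_d(W_{L,x})\ge0$ for all $L$ and $x$ and every representation $\rho$ of $\cal T$.
\end{prop}

\begin{proof}
By Proposition~\ref{model} we may work with a monotone $Q$. Constants may now depend on $L$, but not on the class.

\emph{Step 1. The geometry of a class.} Let $S$ be a class of height $a$, and let $J$ be the smallest interval containing it. Put $\mu(\gamma)=\min(m(\gamma),|J|)$. Since $g\ge a$ on $J$, Lemma~\ref{blo} gives $g_J\le L+C_0$ on $S$. So for some constant $\beta\in(0,1)$,
\begin{equation}\label{gap}
|t-\gamma|\ge\beta\mu(\gamma)\quad\text{for all $t\in S$ and all cuts $\gamma$.}
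\end{equation}
Also each $t\in S$ lies in boundedly many members of $\cal F$ of length at most $|J|$. Indeed, the midpoint of each halved one contributes at least $\log2$ to $g_J(t)$, and a thin member has no thin child.

Call a member of $\cal F$ \emph{live} if it meets $S$. Let $\gamma$ and $\gamma'$ be distinct endpoints of live members. Then $|\gamma-\gamma'|\ge\beta\mu(\gamma)/2$. For otherwise \eqref{gap} forces the live member at $\gamma'$ to have length more than $\beta\mu(\gamma)/2$, contradicting \eqref{sep}. If $\gamma$ lies between two points of $S$, let $V_\gamma$ consist of the first $\lceil\beta\mu(\gamma)/16\rceil$ points to its right. Either $V_\gamma$ is a single point, or $|V_\gamma|\le\beta\mu(\gamma)/8$ and $V_\gamma$ misses $S$. In both cases it lies in $J$, to the left of the next endpoint of a live member. Its distance from $S$ is $O(\mu(\gamma))=O(|V_\gamma|)$.

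\emph{Step 2. Hosts.} We shall choose hosts inside intervals $V\subseteq J$ whose distance from $S$ is $O(|V|)$. Apply Lemma~\ref{blo} to the smallest interval containing $V$ and a nearest point of $S$. It shows that $a\le g<a+L'$ on at least half of $V$, where $L'$ is a fixed multiple of $L$. By \emph{a host in $V$} we mean a subset of $V$ on which these inequalities hold, whose cardinality is a power of two and at least $|V|/4$.

The operator $W_{L,x}$ is a finite sum of parts, in each of which the heights are congruent modulo $L'$. It is enough to treat one part, which we again call $W$. It acts on the space $\cal E=\bigoplus_S\ell^2(S)\otimes\bb C^d$, summed over its classes, and $\Re W\ge c$ there. Hosts chosen for different classes are now disjoint.

Give each live member a left time and a right time. For a singleton $\{t\}$, both are the host $\{t\}$. For other members they are the times of the endpoints. Here a cut $\gamma$ has time $-\infty$ or $\infty$ if it lies to the left or right of $J$, and otherwise its time is a fixed host in $V_\gamma$. By Step~1, these hosts form a host family, and within each class the times are weakly in the same order as the cuts and points that they represent.

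\emph{Step 3. Layers.} In the tree of live members for $S$, identify a member with its child whenever their times agree, and give it the type of the child. Along a branch, the times of members longer than $|J|$ change at most once, by \eqref{sep}. With Step~1, this shows that the resulting trees have depth at most a constant $N$. Repeat singletons so that all branches have depth $N$. Level $0$ then consists of the classes, with times $\mp\infty$, and level $N$ consists of their points.

The members at level $k<N$ form a layer. The node of $I'$ runs from its left time to its right time. Each live child $I$ gives a slot with space $\ell^2(I\cap S)\otimes\bb C^d$, and any remaining stretches are slots with the zero space. The dimension requirements hold because $|I\cap S|\le\mu(\gamma)$ for each endpoint $\gamma$ of a member $I$. Let $W^{(k)}$ be the block diagonal part of $W$ for level $k$. We claim that in this layer
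\begin{equation}\label{step}
\Re\Psi(W^{(k)})\ge0.
\end{equation}

The different types of node can be treated separately, and repeated singletons contribute zero. On a terminal or halved node, the path of $\Re\Psi(W^{(k)})$ is a sum of boundedly many bars, by \eqref{path}. For a terminal node they have bounded rank. For a halved node they have rank $O(\mu(\gamma))$ for each of the three cuts $\gamma$ involved. So \eqref{step} holds on these nodes.

In a thin node, give the slot of a live child $I$ the weight $\min(|I|,M|J|)$, and give the other slots weight zero. The nonzero weights are at least $M$. Their sum is at most $\min(|I'|,(2M+1)|J|)$, and (R1) follows. To check (R2), let $\gamma_j<\gamma_{j+1}$ be the cuts with consecutive interior times $t_j,t_{j+1}$. Choose $t_j^+$ as a host in the second quarter of the child starting at $\gamma_j$, and $t_{j+1}^-$ as a host in the third quarter of the child ending at $\gamma_{j+1}$. These children lie in $J$. Each is live or adjacent to a live child, and adjacent children have lengths within a factor $2$. So the hosts exist, and $64|t_j^\pm|\ge m_j+m_{j+1}$. By \eqref{gap}, the child starting at $\gamma_j$ has length at least $\beta\mu(\gamma_j)/2$. Hence $V_{\gamma_j}$ lies in its first quarter, and the order required in (R2) holds.

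Finally, the Hilbert--Schmidt sum in Theorem~\ref{thin} for the slot of $I$ is at most $\min(\epsilon|I|,2d|J|)$, by \eqref{good}. This is at most $\epsilon$ times the weight. So that theorem gives \eqref{step} on the thin nodes.

\emph{Step 4. Schur complements.} Let $A_k$ and $B_k$ be the operators $Q_\tau$ for the timings of $\cal E$ by the left and the right times at level $k$. Put
\[X=W+W^*,\qquad X_k=W^{(k)}+W^{(k)*},\qquad G_k=X_k^{-1}(W-W^{(k)}),\]
\[\Theta_k=A_kW+W^*A_k-G_k^*X_k(B_k-A_k)G_k.\]
Then $\Theta_0=0$ and $\Theta_N=2\Re((1\otimes Q)W)$. So it is enough to prove $\Theta_k\le\Theta_{k+1}$.

Fix a class and a time $e$. Let $R_k$ be the projection onto the members at level $k$ whose left time is at least $e$. Let $D_k$ be the projection onto the member, if any, whose left time is less than $e$ and whose right time is at least $e$. By triangularity, $R_kW=R_kWR_k$ and $D_kXR_k=D_kX_kG_k$. Put $z_k=R_k-D_kG_k$. It follows that $D_kXz_k=0$, and that the path of $\Theta_k$ has the value $z_k^*Xz_k$ at $e$.

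The difference $z_{k+1}-z_k$ vanishes if $D_k=0$. Otherwise $e$ lies in the $j$th slot of the node given by $D_k$, for some $j$, and
\[z_{k+1}-z_k=\Gamma_jb,\qquad\text{where}\quad b=\begin{bmatrix}1+G_k\\G_k-G_{k+1}\\G_k\end{bmatrix}.\]
Its range lies in that of $D_k$. Therefore
\[z_{k+1}^*Xz_{k+1}-z_k^*Xz_k=b^*\Gamma_j^*X_k\Gamma_jb.\]
By \eqref{path} and Lemma~\ref{calc}(2), $\Theta_{k+1}-\Theta_k=2b^*\Re\Psi(W^{(k)})b$. This is positive by \eqref{step}.
\end{proof}

We come to the main theorem.

\begin{thm}\label{main}
Every contractive representation of the algebra of upper triangular operators on $\ell^2(\bb N)$ is completely contractive.
\end{thm}

\begin{proof}
By the Cayley transform, it is enough to show that $\Re\rho_d(W)\ge0$ whenever $W\in M_d(\cal T)$, $\norm W\le1$ and $\Re W\ge c>0$. By Theorem~\ref{tight} we may assume that $\rho$ is tight. If $W$ is block diagonal with finite blocks, the conclusion follows from Propositions~\ref{decouple} and~\ref{finite}.

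For general $W$ and $\eta>0$, choose $n_1<n_2<\cdots$ with $\norm{P_{[1,n_k]}WP_{(n_{k+1},\infty)}}\le2^{-k}\eta$. Then $W$ is within $\eta$ of its block bidiagonal part for the intervals determined by the $n_k$. Group these intervals into consecutive runs of $N$, in each of the $N$ possible ways, allowing a shorter first run. The corresponding block diagonal parts of $W$ are contractions with real part at least $c$, and their average is within $2\eta+1/N$ of $W$.
\end{proof}

\section{Matrix Factorization and General Nests}

By a theorem of Blecher and Paulsen (\cite{BP}, \cite[Corollary 18.11]{Pa}), all representations of a unital operator algebra $\cal A$ are completely contractive if and only if each $W$ in the open unit ball of each $M_d(\cal A)$ has a factorization
\begin{equation}\label{fact}
W=C_0D_1C_1\cdots D_mC_m .
\end{equation}
Here the $C_i$ are scalar matrices and the $D_i$ are diagonal matrices over $\cal A$, all of norm less than one. For each block triangular algebra, such factorizations exist by~\cite{PP}. Theorem~\ref{main} shows that one formula serves for all of these algebras. Universal formulas of this kind were considered for $C^*$-algebras by Hadwin and Paulsen~\cite{HP}.

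\begin{thm}\label{uniform}
For $d\ge1$ and $0<\theta<1$ there are $m$ and scalar contractions $C_0,\dots,C_m$ with the following property. If $\cal A$ is an algebra of block upper triangular matrices, of any size, and $W\in M_d(\cal A)$ has norm at most $\theta$, then \eqref{fact} holds with diagonal contractions $D_i$ over $\cal A$.
\end{thm}

\begin{proof}
Choose a sequence of pairs $(\cal A_k,W_k)$ that contains a dense set of such $W$ for each block upper triangular algebra, and put $\cal A=\prod\cal A_k$. The upper triangular elements of $\cal A$ form a subalgebra $\cal A'$ of $\cal T$, which is the range of a contractive idempotent homomorphism on $\cal T$. By Theorem~\ref{main}, a representation of $\cal A$ is completely contractive on $\cal A'$. By the QR decomposition of the diagonal blocks, each element of $M_d(\cal A)$ is a unitary in $M_d(\cal A\cap\cal A^*)$ times an element of $M_d(\cal A')$. So the representation is completely contractive on $\cal A$. Apply \eqref{fact} to the element $(W_k)$. The resulting scalar matrices serve for every $W_k$, and by compactness for every $W$.
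\end{proof}

The use of approximate units that are quasicentral uniformly over a nest comes from the perturbation theory of Andersen and Arveson; see~\cite{Ar4,Da}.

\begin{thm}\label{nest}
Every contractive representation of a nest algebra is completely contractive.
\end{thm}

\begin{proof}
Let $\cal N$ be a nest on $\cal H$, and let $W\in M_d(\Alg\cal N)$ with $\norm W\le\theta<1$. Take $m$ and the $C_i$ from Theorem~\ref{uniform}, and fix $\eta\in(0,1)$ and $L\ge3$. We show that $W$ is within $O(\eta+1/L)$ of an average of $L$ operators $aW'a'$. Here $W'$ has the form \eqref{fact} with diagonal contractions over $\Alg\cal N$, and $a,a'\in\Alg\cal N$ have norm at most $1+9\eta$ and act entrywise. This gives $\norm{\rho_d(W)}\le1$ for every representation $\rho$.

For each vector $\xi$ the set $\cal N\xi$ is separable. So $\cal H$ is a direct sum of separable subspaces that reduce $\cal N$ and the entries of $W$. The assertion passes to direct sums, and we may assume that $\cal H$ is separable.

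Let $P_c$ be the complement of the sum of the atoms of $\cal N$. Choose an orthonormal basis, each vector of which lies in an atom or in $P_c\cal H$. The nest is compact in the strong operator topology. The norm continuous functions from $\cal N$ to the compact operators form an ideal in the $C^*$-algebra of bounded $*$-strongly continuous operator functions. The initial coordinate projections are an approximate unit for this ideal, and their convex hull contains a quasicentral one~\cite{Ar3}. We thus obtain finite rank positive diagonal contractions $u_k\uparrow1$ with $u_{k+1}u_k=u_k$ and
\[\sum_k\Big(\norm{[u_k,W]}+\sup_{P\in\cal N}\norm{[u_k,P]}\Big)\le\eta.\]
Put $u_k=0$ for $k\le0$, and $\chi_k=u_{k+L-1}-u_k$. Then $\norm{1-\frac1L\sum_k\chi_k^2}\le2/L$. So $W$ is within $2\eta+2/L$ of the average of the $L$ operators $\sum\chi_kW\chi_k$, where $k$ runs through a residue class modulo $L$. Fix one such class. Its $\chi_k$ have orthogonal ranges.

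For each $k$, choose a finite subnest $\cal N_k$, and call the differences of its consecutive elements \emph{cells}. We can arrange that every atom not annihilated by $\chi_k$ is a cell, and that $\norm{F\chi_k}\le2^{-|k|}\eta$ for every cell $F$ that is not an atom. Let $\cal H_k$ be the sum of the spaces $F\chi_k\cal H$ over all cells. The compression $W_k$ of $W$ to $\cal H_k$ is a matrix over the corresponding block upper triangular algebra $\cal A_k$.

If $F$ is a cell with $FP_c\ne0$, divide it into consecutive intervals $F_0,\dots,F_m$ of $\cal N$ such that each $F_iP_c$ has infinite rank. For $0\le i\le m$, choose an isometry $J_i:\bigoplus_k\cal H_k\to\cal H$ as follows. It is the inclusion on $F\cal H_k$ if the cell $F$ is an atom, and otherwise it maps $F\cal H_k$ into $F_iP_c\cal H$. Then $J_{i-1}(\prod\cal A_k)J_i^*\subseteq\Alg\cal N$. By Theorem~\ref{uniform}, $\bigoplus W_k$ has a factorization \eqref{fact} over $\prod\cal A_k$. So
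\[W'=J_0\Big(\bigoplus W_k\Big)J_m^*=C_0(J_0D_1J_1^*)C_1\cdots(J_{m-1}D_mJ_m^*)C_m\]
has the required form.

Define contractions $S_i$ on $\cal H$ by $S_i\xi=J_i((\chi_k\xi)_k)$. Then $\sum\chi_kW\chi_k=S_0^*W'S_m$. Given $P\in\cal N$, let $P_k$ be the largest element of $\cal N_k$ below $P$. The restriction of $J_i$ to $\cal H_k$ commutes with $P_k$, and $P-P_k$ is zero or lies under a cell that is not an atom. Therefore
\[\norm{[S_i,P]}\le\sum_k\big(\norm{[\chi_k,P_k]}+2^{1-|k|}\eta\big)\le8\eta.\]
Arveson's distance formula~\cite{Ar2} states that $\operatorname{dist}(S,\Alg\cal N)=\sup_{P\in\cal N}\norm{(1-P)SP}$. So there are $a,a'\in\Alg\cal N$ within $9\eta$ of $S_0^*$ and $S_m$, which completes the proof.
\end{proof}

Our argument depends on the order of a basis and on the paving theorem, and neither is available in a general noncommutative logmodular algebra. The following case of the problem of Paulsen and Raghupathi seems the natural one to consider next.

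\begin{ques}
Is every contractive representation of a finite maximal subdiagonal algebra completely contractive?
\end{ques}

\end{document}
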